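\documentclass{amsart}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{mathtools, amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{url,hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lo}{bot}
\DeclareMathOperator{\hi}{top}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
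\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathcal{R}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\tensor}{\otimes}
\newcommand{\isom}{\cong}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Vanishing of cohomology on flag varieties]{Carry complexes\\ and the vanishing of cohomology on flag varieties\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a flag variety $G/B$ in characteristic $p$, the degrees in which a line bundle has cohomology depend on the base-$p$ digits of its weight. This dependence has been worked out only in a few cases, such as the incidence correspondence. We prove that, for every $G$ and every $p$, the lowest and the highest of these degrees are computed by a finite automaton that reads the digits. In particular, an automaton recognizes the line bundles that obey the Borel--Weil--Bott theorem. For $\SL_4$, the first open case in type $A$, we show that the nonvanishing degrees form an interval, so the automaton decides the vanishing of every cohomology group. The main theorem extends to twists of homogeneous vector bundles and to nonreduced stabilizers. We deduce that all $q$-ample thresholds on $G/B$ are rational, and we show that the $2$-ample cone of $\SL_4/B$ is nevertheless not semialgebraic.
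\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

In characteristic zero, the Borel--Weil--Bott theorem tells us which cohomology groups $H^i(G/B,\OO(\lambda))$ of a line bundle on a flag variety are nonzero. In characteristic $p$, one line bundle can have cohomology in several degrees, and it is an old problem to say in which. This is Problem 2.5 of Andersen's survey \cite{And22} and Problem 1.2 of Gao--Raicu--VandeBogert \cite{GRV}, who point out that it is open already for $\SL_4$.

Where the answer is known, it is phrased in terms of the base-$p$ digits of $\lambda$. The best understood case is the incidence correspondence of points and hyperplanes, studied by Gao--Raicu \cite{GR}, O'Dorney \cite{OD}, and Kyomuhangi--Marangone--Raicu--Reed \cite{KMRR24,KMRR26}. O'Dorney's even-carry polynomials, and the tiles by which he proposes to generalize them, suggest that the digits can be processed one at a time, with only a finite amount of information carried from each place to the next. These results rely on the special geometry of a bilinear hypersurface. For a general group, the published criteria cover only $H^0$, $H^1$, and their Serre duals.

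Our main result (Theorem \ref{thm:main}) is that a finite carry suffices, for all $G$ and $p$, to determine the range of degrees in which cohomology occurs. Precisely, \emph{the lowest and the highest degree $i$ with $H^i(G/B,\OO(\lambda)) \neq 0$ are computed by a finite automaton reading the base-$p$ digits of $\lambda$, and this automaton can be constructed from $G$ and $p$.} It also tells us whether $\OO(\lambda)$ is acyclic, and whether its cohomology has the same characters as in characteristic zero. What is carried from one digit to the next is a complex of $B$-modules, which we call a \emph{carry complex}. The heart of the proof is that only finitely many carry complexes occur.

The theorem extends to homogeneous varieties with nonreduced stabilizer (Theorem \ref{thm:GP}) and governs the regularity of all Schur and Weyl functors of the tautological bundle on projective space (Corollary \ref{cor:reg}). For $\SL_4$ we prove that the nonvanishing degrees have no gaps (Theorem \ref{thm:SL4}), so that the automaton settles the vanishing problem in every degree. In Section \ref{sec:ample} we turn to partial ampleness. Each rational line in an ample direction enters the $q$-ample cone of $G/B$ at a computable rational point (Theorem \ref{thm:threshold}). Yet the $2$-ample cone of $\SL_4/B$ cannot be described by finitely many polynomial inequalities (Theorem \ref{thm:wild}).

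Our results have three limits. We do not compute characters. For general $G$, we do not decide the vanishing of an individual group strictly between the two extreme degrees (see Section \ref{sec:questions}). Finally, our bound on the size of the automaton is very large, and we have not tabulated any new case.

Several ideas below have a history. Recursions that pass from one digit to the next through auxiliary $B$-modules are due to Donkin \cite{Don02,Don07}. Andersen \cite{And79} studied $H^1$ through its socle, as we do for the lowest cohomology group. That low-degree cohomology of a unipotent group involves only short sums of $p$-power multiples of roots goes back to Cline--Parshall--Scott--van der Kallen \cite{CPSK}, and counting such sums is a known way to bound cohomology \cite{Bound}. Finiteness over a finite field is used to produce automata and $p$-fractals, in other settings, by Derksen \cite{Derksen} and Monsky--Teixeira \cite{MT}.

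\section{Line bundles on \texorpdfstring{$G/B$}{G/B} in characteristic \texorpdfstring{$p$}{p}}

\subsection{Notation} \label{sec:notation}
Cohomology commutes with extension of scalars, and a flag variety depends only on the root system. So we lose nothing by taking $G$ to be a split, simply connected, semisimple group over $\FF_p$, of rank $n \geq 1$. All modules are rational and defined over $\FF_p$. As in Jantzen \cite{Jantzen}, the roots of the Borel subgroup $B = TU$ are the negative ones. We use the following notation.
\begin{itemize}
  \item $X$ is the weight lattice, identified with $\ZZ^n$ by the fundamental weights. Thus $X^+ = \ZZ_{\geq 0}^n$ is the set of dominant weights and $\rho = (1,\ldots,1)$. We put $X_r = \{0,\ldots,p^r-1\}^n$.
  \item $Q^+$ is the monoid generated by the simple roots, and $\hgt$ is the linear function equal to $1$ on each simple root.
  \item A weight $\lambda$ also denotes a one-dimensional $B$-module. We write $\OO(\lambda)$ for the associated line bundle, $H^i(\lambda) = H^i(G/B,\OO(\lambda))$, and $N = \dim G/B$.
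  \item $L(\mu)$ is the simple $G$-module of highest weight $\mu \in X^+$.
  \item $F$ is the Frobenius endomorphism, and $G_1$, $B_1$, $U_1$, $T_1$ are its kernels.
\end{itemize}
If $\lambda+\rho$ lies on no wall, the \emph{Bott degree} of $\lambda$ is the number of positive roots $\beta$ with $\langle \lambda+\rho,\beta^\vee\rangle < 0$. It is the only degree in which $\OO(\lambda)$ has cohomology in characteristic zero. If $\lambda+\rho$ lies on a wall, there is no cohomology in characteristic zero.

We need the following standard facts.
\begin{itemize}
  \item We have $H^0(\lambda) \neq 0$ exactly when $\lambda$ is dominant, and then the higher cohomology vanishes (Kempf). If $\lambda+\rho$ has a zero coordinate, then all cohomology vanishes. Serre duality reads $H^i(\lambda)^* \isom H^{N-i}(-\lambda-2\rho)$. See \cite[II.2, II.4, II.5]{Jantzen}.
  \item If $H^i(\lambda) \neq 0$, then $H^i(p\lambda) \neq 0$ \cite[Corollary 2.7]{And80}.
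  \item For $\nu \in X_r$ and $\mu \in X^+$, we have $L(\nu+p^r\mu) \isom L(\nu) \tensor (F^r)^*L(\mu)$ (Steinberg). For $\nu \in X_1$, the module $L(\nu)$ remains simple over $G_1$ (Curtis), and so its space of $U_1$-invariants is its lowest weight line. See \cite[II.3]{Jantzen}.
  \item For a $B$-module $M$, we have $H^j(B,M) = H^j(U,M)^T$ and $H^j(B_1,M) = H^j(U_1,M)^{T_1}$. The cohomology of $U$ is computed by the normalized Hochschild complex, whose $j$th term is $M \tensor I^{\tensor j}$, where $I$ is the augmentation ideal of $\FF_p[U]$. The same holds for $U_1$. In both cases the weights of $I$ lie in $Q^+ \setminus \{0\}$ and have finite multiplicity.
\end{itemize}
The last fact shows that $H^j(B,\eta)$ is finite-dimensional for every weight $\eta$, and that it vanishes unless $-\eta \in Q^+$.

\subsection{Automatic functions} \label{sec:auto}
Call an element of $\{0,\ldots,p-1\}^k$ a \emph{digit}. For all large $r$, a vector $x \in \ZZ^k$ has a unique expansion
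\begin{equation} \label{eq:digits}
  x = d_0 + pd_1 + \cdots + p^{r-1}d_{r-1} + p^r\epsilon,
\end{equation}
where the $d_s$ are digits and $\epsilon \in \{0,-1\}^k$ records the signs of the coordinates.

\begin{defn}
An \emph{automaton} consists of a finite set of states, an initial state $\sigma_0$, a rule assigning a state $\sigma \cdot d$ to each state $\sigma$ and digit $d$, and an output $o(\sigma,\epsilon)$ for each state $\sigma$ and each $\epsilon \in \{0,-1\}^k$. A function $f$ on $\ZZ^k$ is \emph{$p$-automatic} if there is an automaton such that
\[
  f(x) = o(\sigma_0 \cdot d_0 \cdots d_{r-1}, \epsilon)
\]
for every expansion \eqref{eq:digits}. A set is $p$-automatic if its indicator function is.
\end{defn}

The substitution $x_i \mapsto -1-x_i$ replaces each base-$p$ digit $a$ of $x_i$ by $p-1-a$. So this is the usual notion, applied on each orthant. A function with finitely many values is $p$-automatic exactly when its fibers are. We use two published results.
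\begin{itemize}
  \item (B\"uchi, Bruy\`ere; see \cite{BHMV}.) A set defined by a first-order formula in terms of $+$, $<$, and finitely many $p$-automatic sets is $p$-automatic, and an automaton for it can be computed from the given ones. In particular, affine substitutions with integer coefficients preserve automaticity.
  \item (Schaeffer--Shallit \cite[\S 3]{SS}.) If $S \subset \ZZ_{>0} \times \ZZ_{\geq 0}$ is nonempty and $p$-automatic, then $\sup\{b/a : (a,b) \in S\}$ is rational or infinite, and it can be computed from an automaton for $S$.
\end{itemize}

\subsection{Interpretations of the lowest degree}
For a vector bundle $\E$ on a projective variety, let $\lo(\E)$ and $\hi(\E)$ be the least and the greatest $i$ with $H^i(\E) \neq 0$. If there is no such $i$, we set $\lo(\E) = \infty$ and $\hi(\E) = -\infty$. We use the same notation for a module that induces $\E$.

\begin{prop} \label{prop:socle}
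Let $P \subset G$ be a closed subgroup scheme containing $B$, and let $\E$ be the bundle on $G/P$ induced by a finite-dimensional $P$-module $E$. Then
\[
  \lo(E) = \inf\{j : \Ext^j_P(L(\mu),E) \neq 0 \text{ for some } \mu \in X^+\}.
\]
If $j = \lo(E)$ is finite, then $\Ext^j_P(L(\mu),E) \isom \Hom_G(L(\mu),H^j(G/P,\E))$ for all $\mu \in X^+$.
\end{prop}
\begin{proof}
Use the spectral sequence $\Ext^a_G(L(\mu),H^b(G/P,\E)) \Rightarrow \Ext^{a+b}_P(L(\mu),E)$ of \cite[I.4.5, I.5.12]{Jantzen}, and the fact that a nonzero $G$-module has a simple submodule.
\end{proof}

The next two observations will be used for $\SL_4$.

\begin{prop} \label{prop:levi}
Let $J$ be a set of simple roots with $\langle \lambda+\rho,\alpha^\vee\rangle < 0$ for all $\alpha \in J$. Let $P_J \supset B$ be the corresponding parabolic subgroup, and put $m = \dim P_J/B$ and $M = H^m(P_J/B,\OO(\lambda))$. Then $H^i(\lambda) = 0$ for $i < m$, and $H^m(\lambda) = \Ind_{P_J}^G M$. If $L(\mu)$ is a submodule of $H^m(\lambda)$, then $\mu \in \lambda + \ZZ J$.
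\end{prop}
\begin{proof}
By Kempf vanishing and Serre duality, $M$ is the only nonzero cohomology group of $\OO(\lambda)$ on $P_J/B$. The first two assertions follow from the Leray spectral sequence. A submodule $L(\mu)$ gives a nonzero $P_J$-map $L(\mu) \to M$. The highest weight vector generates $L(\mu)$ over $B$, so $\mu$ is a weight of $M$. All weights of $M$ lie in $\lambda + \ZZ J$.
\end{proof}

\begin{prop} \label{prop:isolated}
If $H^i(\lambda) \neq 0$ and $H^{i-1}(\lambda) = H^{i+1}(\lambda) = 0$, then $i$ is the Bott degree of $\lambda$.
\end{prop}
\begin{proof}
Let $H^j_\ZZ$ be the cohomology of $\OO(\lambda)$ on the flag scheme over $\ZZ$. These groups are finitely generated, and there are exact sequences
\[
  0 \to H^j_\ZZ \tensor \FF_p \to H^j(\lambda) \to \Tor_1^\ZZ(H^{j+1}_\ZZ,\FF_p) \to 0.
\]
Taking $j = i+1$ and $j = i-1$, we see that neither $H^{i+1}_\ZZ$ nor $H^i_\ZZ$ has $p$-torsion. Taking $j = i$, we conclude that $H^i_\ZZ$ has positive rank.
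\end{proof}

\subsection{Known cases}
Here are the main cases in which the vanishing of $H^i(\lambda)$ has been described.
\begin{itemize}
  \item For all $G$, the case $i = 0$ is classical, and the case $i = 1$ is due to Andersen \cite{And79}. By Serre duality these give $i = N$ and $i = N-1$. For $1 < i < N-1$, see the discussion in \cite[\S 4]{And22}.
  \item For $\SL_3$, the answer is due to Griffith \cite{Griffith}. The characters are given recursively in \cite{Don07,Liu,GR} and in closed form in \cite{OD}.
  \item For types $B_2$ and $G_2$, there are partial results in \cite{And81,AK}.
  \item For the incidence correspondence, vanishing is characterized in \cite{GR}, and the characters are computed in \cite{KMRR24,KMRR26}.
  \item For large $\SL_n$ and weights padded with zeros, Raicu--VandeBogert \cite{RV} show that the cohomology stabilizes and compute it for several families.
\end{itemize}

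\section{Carry complexes} \label{sec:carry}

Let $D^+(B)$ be the bounded below derived category of $B$-modules. The exact functor $F^*$ has as its right adjoint the functor $M \mapsto M^{B_1}$, where $M^{B_1}$ is a $B$-module through the isomorphism $B/B_1 \isom B$ induced by $F$. Let $\Phi$ be the derived functor of this adjoint. Then
\begin{equation} \label{eq:adj}
  \RHom_B(F^*A,M) \isom \RHom_B(A,\Phi M).
\end{equation}
For a module $M$, the cohomology $H^j(\Phi M)$ is $H^j(B_1,M)$ with all weights divided by $p$ \cite[I.6]{Jantzen}.

\begin{defn}
An object $K$ of $D^+(B)$ is \emph{admissible} if its cohomology modules $H^j(K)$ are finite-dimensional and vanish outside the range $0 \leq j \leq N$. For such a $K$ and for digits $\nu, d \in X_1$, put
\[
  K \cdot (\nu,d) = \tau_{\leq N}\,\Phi\big(L(\nu)^* \tensor K \tensor d\big).
\]
This is again admissible, since $B_1$ is a finite group scheme. The \emph{carry complexes} of $K$ are the objects
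\begin{equation} \label{eq:Kr}
  K_r = K \cdot (\nu_0,d_0) \cdots (\nu_{r-1},d_{r-1}), \qquad r \geq 0,\quad \nu_s, d_s \in X_1.
\end{equation}
\end{defn}

Here the $d_s$ will be the digits of a line bundle, and the $\nu_s$ will be the digits of a simple module against which we test it. Donkin's recursion keeps track of all composition factors of the cohomology. Testing against simple modules retains much less, and this is why we can bound what is carried.

\begin{prop} \label{prop:carry}
Let $K$ be admissible.
\begin{enumerate}[$($a$)$]
  \item \label{c:rec} For $\nu, d \in X_1$, $\mu \in X^+$, $\lambda \in X$, and $j \leq N$, we have
  \[
    \Ext^j_B\big(L(\nu+p\mu), K \tensor (d+p\lambda)\big) \isom \Ext^j_B\big(L(\mu), (K \cdot (\nu,d)) \tensor \lambda\big).
  \]
  \item \label{c:wt} There is a finite set $\Gamma \subset Q^+ \setminus \{0\}$, depending only on $G$ and $p$, with the following property. If $K_r$ is as in \eqref{eq:Kr}, then every weight $\eta$ of $H^j(K_r)$ satisfies
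  \begin{equation} \label{eq:carry}
    p^r\eta = \eta_0 + \sum_{s<r} p^s(d_s - \nu_s + \gamma_s),
  \end{equation}
  where $\eta_0$ is a weight of $H^*(K)$, each $\gamma_s$ lies in $\Gamma \cup \{0\}$, and at most $j$ of the $\gamma_s$ are nonzero.
  \item \label{c:dim} The weights of $H^*(K_r)$ lie in a finite set $\Omega$, and $\dim H^*(K_r)$ is at most a constant $D$, where $\Omega$ and $D$ depend on $K$ but not on $r$ or the digits.
  \item \label{c:fin} Up to isomorphism, $K$ has only finitely many carry complexes.
\end{enumerate}
\end{prop}
\begin{proof}
\begin{enumerate}[$($a$)$]
\item By Steinberg's theorem and \eqref{eq:adj},
\begin{align*}
  \RHom_B\big(L(\nu+p\mu), K \tensor (d+p\lambda)\big)
  &\isom \RHom_B\big(F^*(L(\mu) \tensor (-\lambda)), L(\nu)^* \tensor K \tensor d\big) \\
  &\isom \RHom_B\big(L(\mu), \Phi(L(\nu)^* \tensor K \tensor d) \tensor \lambda\big).
\end{align*}
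Applying $\tau_{\leq N}$ to the second argument does not change $\Ext^j$ for $j \leq N$.

\item For $\nu \in X_1$, let $c_\nu(j,\gamma)$ be the multiplicity of the weight $\gamma-\nu$ in $H^j(U_1,L(\nu)^*)$. The module $L(\nu)^*$ is simple with restricted highest weight, and its lowest weight is $-\nu$. So Curtis's theorem gives
\begin{equation} \label{eq:deg0}
  c_\nu(0,0) = 1, \qquad c_\nu(0,\gamma) = 0 \quad (\gamma \neq 0).
\end{equation}
For $j > 0$, the weights of $L(\nu)^* \tensor I^{\tensor j}$ lie in $-\nu + (Q^+ \setminus \{0\})$, so $c_\nu(j,\gamma) = 0$ unless $\gamma \in Q^+ \setminus \{0\}$. Let $\Gamma$ be the finite set of all $\gamma$ such that $c_\nu(j,\gamma) \neq 0$ for some $\nu \in X_1$ and some $1 \leq j \leq N$.

For a weight $\eta$ we have
\[
  H^b(B_1, L(\nu)^* \tensor \eta \tensor d) = \big(H^b(U_1,L(\nu)^*) \tensor (\eta+d)\big)^{T_1}.
\]
Hence the weight $\eta'$ occurs in $H^b(\Phi(L(\nu)^* \tensor \eta \tensor d))$ with multiplicity $c_\nu(b,p\eta'-\eta-d+\nu)$. The simple $B$-modules are the characters, so $K$ is an iterated extension of objects $\eta[-a]$, each used $\dim H^a(K)_\eta$ times. The long exact sequences give
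\[
  \dim H^j(K \cdot (\nu,d))_{\eta'} \leq \sum_{a+b=j} \sum_\eta \dim H^a(K)_\eta \; c_\nu(b,p\eta'-\eta-d+\nu).
\]
Iterating, we obtain for $j \leq N$
\begin{equation} \label{eq:paths}
  \dim H^j(K_r)_\eta \leq \sum \dim H^a(K)_{\eta_0} \prod_{s<r} c_{\nu_s}(b_s,\gamma_s),
\end{equation}
where the sum runs over all $a$, $\eta_0$, $(b_s)$, $(\gamma_s)$ that satisfy \eqref{eq:carry} and $a + \sum_s b_s = j$. In a nonzero term, at most $j$ of the $b_s$ are positive. For those indices $\gamma_s \in \Gamma$. For all the others, $\gamma_s = 0$ and the corresponding factor is $1$, by \eqref{eq:deg0}.

\item Fix a norm on $X \tensor \RR$. Dividing \eqref{eq:carry} by $p^r$ shows that $|\eta| \leq |\eta_0| + \max|d-\nu+\gamma|$, the maximum being over $d,\nu \in X_1$ and $\gamma \in \Gamma \cup \{0\}$. This gives the set $\Omega$.

It remains to bound the right side of \eqref{eq:paths}. Each product has at most $N$ factors other than $1$, and these are taken from a fixed finite list of numbers. There are boundedly many choices of $a$ and $\eta_0$. Once $(\gamma_s)$ is chosen, there are at most $N^N$ choices of $(b_s)$. So it suffices to bound the number of sequences $(\gamma_s)$.

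Given the digits, $\eta$, and $\eta_0$, equation \eqref{eq:carry} prescribes the sum
\[
  \delta = \sum_s p^s\gamma_s.
\]
Let $h$ be the largest height of an element of $\Gamma$. Every element of $\Gamma$ has height at least $1$, so the terms of this sum cannot cancel. If $\delta = 0$, then all $\gamma_s$ vanish. Otherwise, the largest index $s$ with $\gamma_s \neq 0$ satisfies
\[
  p^s \leq \hgt\delta \leq Nh\,p^s.
\]
This leaves at most $1+\log_p(Nh)$ choices for $s$, and there are $|\Gamma|$ choices for $\gamma_s$. Subtract $p^s\gamma_s$ from $\delta$ and repeat. After at most $N$ steps nothing is left, so there are at most $\big(|\Gamma|(1+\log_p(Nh))\big)^N$ sequences.

\item We show by induction on $t$ that there are finitely many isomorphism classes of admissible $M$ with $\dim H^*(M) = t$ and with all weights of $H^*(M)$ in $\Omega$. The case $t = 0$ is clear. For $t > 0$, let $a$ be maximal with $H^a(M) \neq 0$, and choose a one-dimensional quotient $\eta$ of $H^a(M)$. This gives a distinguished triangle
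\[
  M' \to M \to \eta[-a] \to M'[1],
\]
in which $M'$ is admissible, has its weights in $\Omega$, and has $\dim H^*(M') = t-1$. Up to isomorphism, $M$ is determined by $M'$, $a$, $\eta$, and a class in $\Ext^{a+1}_B(\eta,M')$. This space has dimension at most
\[
  \sum_{b,\eta'} \dim H^b(M')_{\eta'} \cdot \dim H^{a+1-b}(B,\eta'-\eta) < \infty.
\]
Since the ground field is finite, it is a finite set. Now apply \ref{c:dim}. \qedhere
\end{enumerate}
\end{proof}

We can now build the automaton.

\begin{thm} \label{thm:main}
Let $G$ and $p$ be arbitrary, and let $E$ be a finite-dimensional $B$-module, for instance the trivial one.
\begin{enumerate}[$($a$)$]
  \item \label{m:deg} The functions $\lambda \mapsto \lo(E \tensor \lambda)$ and $\lambda \mapsto \hi(E \tensor \lambda)$ on $X = \ZZ^n$ are $p$-automatic. Automata for them can be computed from $G$, $p$, and $E$.
  \item \label{m:soc} The multiplicity of $L(\mu)$ in the socle of the lowest nonzero cohomology module of $E \tensor \lambda$ is a bounded, $p$-automatic function of $(\mu,\lambda)$. (We take it to be $0$ if $\mu \notin X^+$ or if there is no cohomology.)
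\end{enumerate}
\end{thm}
\begin{proof}
For admissible $K$, let $\beta(K)$ be the least $j \leq N$ such that $\Ext^j_B(L(\mu),K) \neq 0$ for some $\mu \in X^+$, and let $\beta(K) = N+1$ if there is no such $j$. By Proposition \ref{prop:socle}, $\beta(E \tensor \lambda)$ equals $\lo(E \tensor \lambda)$ when the latter is finite, and equals $N+1$ otherwise.

Every dominant weight has the form $\nu+p\mu$ with $\nu \in X_1$ and $\mu \in X^+$. So Proposition \ref{prop:carry}\ref{c:rec} gives the recurrence
\begin{equation} \label{eq:recur}
  \beta\big(K \tensor (d+p\lambda)\big) = \min_{\nu \in X_1} \beta\big((K \cdot (\nu,d)) \tensor \lambda\big).
\end{equation}
Take as states the nonempty sets $\K$ of isomorphism classes of carry complexes of $K$. There are finitely many, by Proposition \ref{prop:carry}\ref{c:fin}. Take $\{K\}$ as the initial state, and put
\[
  \K \cdot d = \{M \cdot (\nu,d) : M \in \K,\ \nu \in X_1\}, \qquad o(\K,\epsilon) = \min_{M \in \K}\beta(M \tensor \epsilon).
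\]
By \eqref{eq:recur} and induction on the number of digits, this automaton computes $\lambda \mapsto \beta(K \tensor \lambda)$. Taking $K = E$ shows that $\lambda \mapsto \lo(E \tensor \lambda)$ is $p$-automatic. The same then holds for
\[
  \hi(E \tensor \lambda) = N - \lo\big(E^* \tensor (-\lambda-2\rho)\big).
\]

We next explain how to find such an automaton. The proof of Proposition \ref{prop:carry} bounds the number of carry complexes in terms of the weights of $E$, the numbers $c_\nu(j,\gamma)$, and the dimensions of finitely many groups $H^j(B,\eta)$. All of these can be computed by linear algebra in Hochschild complexes. So we can compute a bound $S$ on the number of states. Each individual value $\lo(E \tensor \lambda)$ is also computable, since it only requires the cohomology of a given coherent sheaf on a projective variety over $\FF_p$. Two automata with at most $S$ states that have the same outputs on all words of length less than $2S$ have the same outputs on all words \cite{Moore}. We may therefore search the automata with at most $S$ states for one that is correct on these finitely many words. This proves \ref{m:deg}.

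For \ref{m:soc}, fix $j \leq N$. Use the carry complexes of $E$ themselves as states, and read the digits $(\nu_s,d_s)$ of $(\mu,\lambda)$ together. In state $M$, if the sign vector of $\mu$ is $0$ and that of $\lambda$ is $\epsilon$, output $\dim\Ext^j_B(L(0),M \tensor \epsilon)$; for other signs of $\mu$, output $0$. By Proposition \ref{prop:carry}\ref{c:rec}, this computes $\dim\Ext^j_B(L(\mu),E \tensor \lambda)$, which is thus bounded and $p$-automatic. Combine this with \ref{m:deg} and Proposition \ref{prop:socle}.
\end{proof}

\begin{cor} \label{cor:bott}
The following subsets of $X$ are $p$-automatic, with computable automata:
\begin{enumerate}[$($a$)$]
  \item for each $m$, the set of $\lambda$ with $H^i(\lambda) = 0$ for all $i \leq m$, and the set of $\lambda$ with $H^i(\lambda) = 0$ for all $i \geq m$;
  \item the set of $\lambda$ for which $\OO(\lambda)$ is acyclic;
  \item the set of $\lambda$ for which every $H^i(\lambda)$ has the character given by the Borel--Weil--Bott theorem.
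\end{enumerate}
\end{cor}
\begin{proof}
The first two are immediate. For the third, the Euler characteristic, as a character of $T$, does not depend on the ground field. Together with Proposition \ref{prop:isolated}, this shows that the condition holds exactly when at most one $H^i(\lambda)$ is nonzero, that is, when $\hi(\lambda) \leq \lo(\lambda)$.
\end{proof}

We record two more consequences of Proposition \ref{prop:carry} for use in Section \ref{sec:ample}.

\begin{prop} \label{prop:sparse}
Suppose that $j = \lo(\lambda)$ is finite.
\begin{enumerate}[$($a$)$]
  \item \label{s:sparse} If $L(\mu)$ is a submodule of $H^j(\lambda)$, then $\mu-\lambda$ is a sum of at most $j$ terms $p^s\gamma$ with $s \geq 0$ and $\gamma \in \Gamma$.
  \item \label{s:descent} There is a constant $C$, depending only on $G$ and $p$, such that for each $r \geq 0$ some $\lambda'' \in X$ satisfies $|\lambda'' - p^{-r}\lambda| \leq C$ and $\lo(\lambda'') \leq j$.
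\end{enumerate}
\end{prop}
\begin{proof}
Let $L(\mu) \subset H^j(\lambda)$, so that $\Ext^j_B(L(\mu),\lambda) \neq 0$. Split off the first $r$ digits:
\[
  \mu = \sum_{s<r}p^s\nu_s + p^r\mu', \qquad \lambda = \sum_{s<r}p^sd_s + p^r\lambda'.
\]
Let $K_r$ be the corresponding carry complex of the trivial module. Then $\Ext^j_B(L(\mu'),K_r \tensor \lambda') \neq 0$. Hence, for some $a \leq j$, there is a weight $\eta \in \Omega$ of $H^a(K_r)$ with
\[
  \Ext^{j-a}_B(L(\mu'),\eta+\lambda') \neq 0.
\]
Taking $\lambda'' = \eta+\lambda'$ proves \ref{s:descent}.

For \ref{s:sparse}, take $r$ so large that $\mu' = 0$ and $p^r > \hgt(\mu-\lambda)$. Then $H^{j-a}(B,\lambda'') \neq 0$, so $-\lambda'' \in Q^+$. Equation \eqref{eq:carry}, with $\eta_0 = 0$, becomes
\[
  \mu-\lambda = \sum_{s<r}p^s\gamma_s + p^r(-\lambda''),
\]
with at most $a$ nonzero $\gamma_s$. Comparing heights gives $\lambda'' = 0$.
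\end{proof}

\subsection{Other homogeneous varieties}
In characteristic $p$, the stabilizer of a point on a projective homogeneous variety need not be reduced. On such varieties even Kempf vanishing can fail \cite{HL}, and they are a source of counterexamples to Kodaira vanishing \cite{Tot19}. The theorem covers them too.

\begin{thm} \label{thm:GP}
Let $P \subset G$ be any closed subgroup scheme containing $B$. Let $\E$ be a homogeneous vector bundle on $G/P$, and let $\L_1,\ldots,\L_k$ be homogeneous line bundles. Then the lowest and highest degrees in which $\E \tensor \L_1^{x_1} \tensor \cdots \tensor \L_k^{x_k}$ has cohomology are $p$-automatic functions of $x \in \ZZ^k$.
\end{thm}
\begin{proof}
The variety $G/P$ is smooth and projective, of dimension at most $N$, and its canonical bundle is homogeneous. By Serre duality it is enough to treat the lowest degree. Let $E$ be the $P$-module inducing $\E$. Let $\chi(x)$ be the character of $P$ inducing $\bigotimes_i\L_i^{x_i}$, and let $\lambda(x) \in X$ be its restriction to $B$; this is linear in $x$.

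Let $P'$ be the reduced subgroup of $P$, an ordinary parabolic subgroup. For large $r$, the map $F^r \colon P \to P$ factors through a homomorphism $\pi \colon P \to P'$. It is faithfully flat, because its restriction to $P'$ is, and its kernel is finite. Let $\Psi$ be the derived functor of taking invariants under this kernel. It is right adjoint to $\pi^*$.

Frobenius commutes with characters, so $\chi(p^ry) = \pi^*(\chi(y)|_{P'})$. For $\nu \in X_r$, $\mu \in X^+$, and $a,y \in \ZZ^k$, the argument of Proposition \ref{prop:carry}\ref{c:rec} gives
\[
  \Ext^j_P\big(L(\nu+p^r\mu),E \tensor \chi(a+p^ry)\big) \isom \Ext^j_{P'}\big(L(\mu),K_{\nu,a} \tensor \chi(y)\big) \qquad (j \leq N),
\]
where $K_{\nu,a} = \tau_{\leq N}\Psi(L(\nu)^* \tensor E \tensor \chi(a))$. Restriction from $P'$ to $B$ preserves Ext groups \cite[II.4.7]{Jantzen}, and it makes $K_{\nu,a}$ admissible. By Proposition \ref{prop:socle},
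\[
  \min\big\{\lo\big(E \tensor \chi(a+p^ry)\big),\,N+1\big\} = \min_{\nu \in X_r}\beta\big(K_{\nu,a} \tensor \lambda(y)\big).
\]
The right side is $p$-automatic in $y$, by the proof of Theorem \ref{thm:main}. Now let $a$ run over representatives of $\ZZ^k/p^r\ZZ^k$.
\end{proof}

\subsection{Relation to the incidence correspondence}
Let $\R$ be the tautological subbundle of rank $k$ on $\PP^k$. The vanishing theorem of Gao--Raicu for the incidence correspondence amounts to a formula for the Castelnuovo--Mumford regularity of the divided power $D^d\R$ in terms of the base-$p$ expansion of $d$ \cite[Theorem 1.3]{GR}. A description by digits exists for every partition.

\begin{cor} \label{cor:reg}
For a partition $\kappa$ with at most $k$ parts, let $\F_\kappa$ be the Schur functor of $\R$ of shape $\kappa$. Then the set of pairs $(\kappa,t) \in \ZZ^{k+1}$ such that $\F_\kappa$ has regularity $t$ is $p$-automatic, with a computable automaton. The same holds for Weyl functors, which include the divided powers.
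\end{cor}
\begin{proof}
Consider the projection $\SL_{k+1}/B \to \PP^k$, whose fibers are the flag varieties of $\R$. By Kempf vanishing and Serre duality on the fibers, $\F_\kappa(e)$ is the only nonzero direct image of a line bundle whose weight is an affine function of $(\kappa,e)$. This direct image sits in degree $0$ for Schur functors and in degree $\binom k2$ for Weyl functors. So $\hi(\F_\kappa(e))$ is $p$-automatic in $(\kappa,e)$. A $t$-regular sheaf is $t'$-regular for all $t' \geq t$, so $\F_\kappa$ is $t$-regular exactly when $\hi(\F_\kappa(t-j)) < j$ for $j = 1,\ldots,k$. Being the least such $t$ is a first-order condition.
\end{proof}

\section{The flag variety of \texorpdfstring{$\SL_4$}{SL4}} \label{sec:SL4}

For $\SL_4$ we have $N = 6$, and the simple roots are
\[
  \alpha_1 = (2,-1,0), \qquad \alpha_2 = (-1,2,-1), \qquad \alpha_3 = (0,-1,2).
\]
In this case the two extreme degrees determine all the others.

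\begin{thm} \label{thm:SL4}
Let $G = \SL_4$, with $p$ arbitrary. Then $H^i(\lambda) \neq 0$ if and only if $\lo(\lambda) \leq i \leq \hi(\lambda)$. Consequently, for every $i$, the set $\{\lambda : H^i(\lambda) \neq 0\}$ is $p$-automatic, with a computable automaton.
\end{thm}
\begin{proof}
Write $\lambda+\rho = (a,b,c)$, and let $S = \{i : H^i(\lambda) \neq 0\}$. If $abc = 0$, then $S$ is empty. Otherwise we may assume, by Serre duality, that at most one of $a,b,c$ is negative. If none is, then $S = \{0\}$.

Suppose that exactly one is negative, so that $0 \notin S$. Let $J$ consist of the other two simple roots. By Kempf vanishing on the fibers of $G/B \to G/P_J$, the cohomology of $\OO(\lambda)$ is that of a bundle on $G/P_J$. This variety is $\PP^3$ if $a$ or $c$ is negative, and it is the four-dimensional Grassmannian if $b$ is negative. In particular $S \subset \{1,2,3,4\}$.

By Proposition \ref{prop:isolated}, $S$ has at most one isolated element, and such an element is the Bott degree. So if $S$ is not an interval, then $b < 0$ and one of the following holds:
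\[
  S = \{1,2,4\} \text{ with Bott degree } 4, \qquad S = \{1,3,4\} \text{ with Bott degree } 1.
\]
Put $d = -b > 0$. The values of $\lambda+\rho$ on the positive coroots are
\[
  a, \quad c, \quad -d, \quad a-d, \quad c-d, \quad a+c-d.
\]
Thus Bott degree $4$ forces $a+c < d$, while Bott degree $1$ forces $a+c > 2d$. In both cases $H^1(\lambda)$ and $H^4(\lambda)$ are nonzero, and we show that this is incompatible with both inequalities.

Since $H^1(\lambda) \neq 0$, Proposition \ref{prop:levi} with $J = \{\alpha_2\}$ gives a dominant weight
\[
  \lambda + x\alpha_2 = (a-1-x,\ -d-1+2x,\ c-1-x).
\]
Adding its coordinates gives $a+c \geq d+3$.

Since $H^4(\lambda) \neq 0$, we have $H^2(-\lambda-2\rho) \neq 0$. Proposition \ref{prop:levi} with $J = \{\alpha_1,\alpha_3\}$ gives a dominant weight
\[
  -\lambda-2\rho + x\alpha_1 + y\alpha_3 = (-a-1+2x,\ d-1-x-y,\ -c-1+2y).
\]
Adding its coordinates with coefficients $1,2,1$ gives $a+c \leq 2d-4$. So $S$ is an interval, and the last assertion follows from Theorem \ref{thm:main}.
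\end{proof}

\section{Partially ample cones} \label{sec:ample}

Let $G$ be arbitrary again, and fix $0 \leq q < N$. Following Totaro \cite{Tot13}, a line bundle $\L$ is \emph{(naively) $q$-ample} if, for each coherent sheaf $\F$, we have $H^i(\F \tensor \L^u) = 0$ for all $i > q$ and all sufficiently large $u$. In characteristic zero, the $q$-ample cones of $G/B$ are polyhedral, being assembled from Weyl chambers (see \cite[\S 9]{Ottem}). In characteristic $p$, Totaro computed them for $\SL_3$ and found different cones, which are still polyhedral.

\subsection{Rationality of thresholds}
Put
\[
  D_q = \{\lambda \in X : \hi(\lambda) > q\}.
\]
This set is $p$-automatic by Theorem \ref{thm:main}. Let $Z_q \subset X \tensor \RR$ be its asymptotic cone, that is, the set of limits of sequences $t_j\lambda_j$ with $\lambda_j \in D_q$, $t_j > 0$, and $t_j \to 0$. This cone is closed. It contains $D_q$, because $pD_q \subset D_q$.

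\begin{prop} \label{prop:cone}
The cone $Z_q$ has the following properties:
\begin{enumerate}[$($a$)$]
  \item \label{z:mono} It is stable under subtracting vectors with nonnegative coordinates.
  \item \label{z:ample} For $\lambda \in X$, the line bundle $\OO(\lambda)$ is $q$-ample if and only if $\lambda \notin Z_q$.
\end{enumerate}
\end{prop}
\begin{proof}
We begin with a standard resolution (compare \cite[\S 3]{Arapura}). Measure regularity with respect to the very ample bundle $\OO(\rho)$. By Kempf vanishing, $\OO(\eta)$ is $N$-regular for every dominant $\eta$. If $\F$ is $t$-regular, there is an exact sequence
\[
  0 \to \F' \to H^0(\F(t\rho)) \tensor \OO(-t\rho) \to \F \to 0.
\]
The sheaf $\F'$ is $(t+N)$-regular. Indeed, the required $H^1$ vanishes because multiplication of sections is surjective for a regular sheaf, and the higher groups vanish because $\F$ is $t$-regular and $\OO$ is $N$-regular. Iterating and using the long exact sequences, we find that
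\begin{equation} \label{eq:res}
  \hi(\F(\lambda)) > q \quad \Longrightarrow \quad \lambda - (t+kN)\rho \in D_q \text{ for some } 0 \leq k \leq N.
\end{equation}

For \ref{z:mono}, let $\xi = \lim t_j\lambda_j \in Z_q$, and let $\eta$ have nonnegative coordinates. Choose $\eta_j \in X^+$ with $t_j\eta_j \to \eta$. Apply \eqref{eq:res} with $\F = \OO(\eta_j)$, $t = N$, and $\lambda = \lambda_j-\eta_j$. It shows that $\lambda_j-\eta_j$ is within a bounded distance of $D_q$. Hence $\xi-\eta \in Z_q$.

For \ref{z:ample}, suppose first that $\OO(\lambda)$ is not $q$-ample. By \eqref{eq:res}, infinitely many positive multiples of $\lambda$ are within a bounded distance of $D_q$, so $\lambda \in Z_q$.

Conversely, suppose that $\lambda = \lim t_j\lambda_j \in Z_q$. By Proposition \ref{prop:sparse}\ref{s:descent} and Serre duality, there is a constant $C'$ such that every point of every set $p^{-r}D_q$, $r \geq 0$, is within $C'$ of $D_q$. Fix an integer $u_0 \geq 1$. For large $j$, choose $r_j \geq 0$ so that $u_j = p^{-r_j}/t_j$ lies in $[u_0,pu_0)$. Then
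\[
  p^{-r_j}\lambda_j - u_j\lambda = u_j(t_j\lambda_j-\lambda) \to 0.
\]
So, for large $j$, the weight $\floor{u_j}\lambda$ is within $C'+|\lambda|+1$ of $D_q$. This distance does not depend on $u_0$. Hence there is a single $\eta \in X$ such that $u\lambda+\eta \in D_q$ for infinitely many positive integers $u$. Taking $\F = \OO(\eta)$ shows that $\OO(\lambda)$ is not $q$-ample.
\end{proof}

Accordingly, we call the complement of $Z_q$ the \emph{$q$-ample cone}.

\begin{thm} \label{thm:threshold}
Let $\lambda,\eta \in X$, with $\OO(\eta)$ ample. There is a rational number $s_0$, computable from $G$, $p$, $q$, $\lambda$, and $\eta$, such that $\lambda+s\eta$ lies in the $q$-ample cone exactly when $s > s_0$. In particular, $q$-ampleness of line bundles on $G/B$ is decidable.
\end{thm}
\begin{proof}
A vector with all coordinates negative lies in $Z_q$, and one with all coordinates positive does not, by Kempf vanishing and Serre duality. By Proposition \ref{prop:cone}\ref{z:mono}, it follows that
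\[
  \{s \in \RR : \lambda+s\eta \in Z_q\} = (-\infty,s_0]
\]
for some real $s_0$. Subtracting a multiple of $\eta$ from $\lambda$, we may assume that all coordinates of $\lambda$ and of $\lambda+\eta$ are negative, so that $s_0 > 0$. The set
\[
  S = \{(a,b) \in \ZZ_{>0} \times \ZZ_{\geq 0} : \lambda'-a\lambda-b\eta \in X^+ \text{ for some } \lambda' \in D_q\}
\]
is $p$-automatic, with a computable automaton. By the theorem of Schaeffer--Shallit, it suffices to show that $s_0 = \sup_{(a,b) \in S} b/a$.

If $(a,b) \in S$, then $a\lambda+b\eta \in Z_q$ by Proposition \ref{prop:cone}\ref{z:mono}, so $b/a \leq s_0$. Conversely, let $a,b$ be positive integers with $b/a < s_0$. Write $\lambda+s_0\eta = \lim t_j\lambda_j$ with $\lambda_j \in D_q$ and $t_j \to 0$, and put $u_j = \floor{1/(at_j)}$. Then
\[
  t_j(\lambda_j - u_ja\lambda - u_jb\eta) \to (s_0-b/a)\eta.
\]
The limit has positive coordinates, so $(u_ja,u_jb) \in S$ for large $j$.
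\end{proof}

\subsection{A cone that is not semialgebraic}
Theorem \ref{thm:threshold} might suggest that the $q$-ample cones are rational polyhedral. This fails as soon as we go beyond $\SL_3$.

\begin{thm} \label{thm:wild}
Let $G = \SL_4$, with $p$ arbitrary. There is no semialgebraic cone in $X \tensor \RR$ whose lattice points are exactly the weights of the $2$-ample line bundles.
\end{thm}
\begin{proof}
By Serre duality, $W = -Z_2$ is the asymptotic cone of $\{\lambda : \lo(\lambda) \leq 3\}$, and it contains this set. We intersect it with the plane sector
\[
  \Sigma = \{-x\alpha_1-y\alpha_2 : 0 < y/2 < x < 2y\}.
\]
The vector $-x\alpha_1-y\alpha_2$ has coordinates $(y-2x,\ x-2y,\ y)$, so the first two coordinates are negative on $\Sigma$. Put $J = \{\alpha_1,\alpha_2\}$.

We first show that every ray in $W \cap \Sigma$ is rational. Let $\xi = \lim t_j\lambda_j \in \Sigma$, where $\lo(\lambda_j) \leq 3$ and $t_j \to 0$. For large $j$, Proposition \ref{prop:levi} applies to $\lambda_j$ and $J$. It shows that $\lo(\lambda_j) = 3$ and that $H^3(\lambda_j)$ has a submodule $L(\mu_j)$ with $\mu_j \in \lambda_j+\ZZ J$. The linear form $\varphi(a,b,c) = a+2b+3c$ vanishes on $J$, so
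\[
  \varphi(t_j\mu_j) = \varphi(t_j\lambda_j) \to \varphi(\xi) = 0.
\]
Since $\mu_j$ is dominant, this forces $t_j\mu_j \to 0$. Therefore $-\xi = \lim t_j(\mu_j-\lambda_j)$.

By Proposition \ref{prop:sparse}\ref{s:sparse}, after passing to a subsequence we may write
\[
  \mu_j-\lambda_j = \sum_{k=1}^m p^{s_{j,k}}\gamma_k, \qquad s_{j,1} \geq \cdots \geq s_{j,m},
\]
where $1 \leq m \leq 3$ and $\gamma_1,\ldots,\gamma_m \in \Gamma$ are independent of $j$. We may also assume that each difference $s_{j,1}-s_{j,k}$ is constant or tends to infinity. Then $p^{-s_{j,1}}(\mu_j-\lambda_j)$ converges to a rational vector of height at least $1$. So $\xi$ spans a rational ray.

We next show that $W \cap \Sigma$ contains infinitely many rays. For $r \geq 0$, put
\[
  \lambda = -(p^r+1)\alpha_1 - 2p^r\alpha_2 = (-2,\ 1-3p^r,\ 2p^r) \in \Sigma.
\]
These weights span distinct rays. By Proposition \ref{prop:levi}, $H^3(\lambda) = \Ind_{P_J}^G M$, where $M = H^3(P_J/B,\OO(\lambda))$. The unipotent radical of $P_J$ acts trivially on $M$. By Serre duality on $P_J/B \isom \SL_3/B$, the $\SL_3$-module $M$ is dual to the sections of $\OO(0,3p^r-3)$, that is, to the space of ternary forms of degree $3p^r-3$. This space has a nonzero $\SL_3$-invariant quotient of dimension one, namely the top graded piece of
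\[
  \FF_p[z_1,z_2,z_3]/(z_1^{p^r},z_2^{p^r},z_3^{p^r}).
\]
So $M$ has a nonzero $\SL_3$-invariant weight vector. Its weight lies in $\lambda+\ZZ J = \ZZ J$ and is orthogonal to $J$, so it is zero. Hence the vector is $P_J$-invariant, $H^3(\lambda) \neq 0$, and $\lambda \in W$.

Now suppose that a cone as in the statement exists. By Proposition \ref{prop:cone}\ref{z:ample}, the negative of its complement is a semialgebraic cone with the same rational rays as $W$. Its intersection with $\Sigma$ is a finite union of rays and open sectors. As it contains infinitely many rays, it contains an open sector. All rational rays of that sector lie in $W$, and $W$ is closed, so the whole sector lies in $W$. This contradicts the fact that every ray in $W \cap \Sigma$ is rational.
\end{proof}

\section{Questions} \label{sec:questions}

The interval property of Theorem \ref{thm:SL4} does not extend to larger groups. Gaps are visible in the stable cohomology of symmetric powers computed in \cite{RV}, and there is one already for $\SL_5$.

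\begin{rem}
Let $G = \SL_5$, $p \geq 5$, and $\lambda = -p\alpha_1$. Then $H^i(\lambda) = H^i(\PP^4,S^p\Omega^1)$. Contraction with the tautological quotient $V \tensor \OO \to \OO(1)$ gives a map
\[
  S^pV \tensor \OO(-p) \to S^{p-1}V \tensor \OO(1-p),
\]
which is locally differentiation with respect to one variable. Its cokernel is $\OO$, and its kernel is an extension of $\OO$ by $S^p\Omega^1$. Its source and target have no cohomology below degree $4$. It follows that $H^1(\lambda)$ and $H^2(\lambda)$ are one-dimensional and that $H^3(\lambda) = 0$. On the other hand $H^4(\lambda) \neq 0$ by semicontinuity, since the Bott degree of $\lambda$ is $4$.
\end{rem}

So the following question does not reduce to Theorem \ref{thm:main}.

\begin{question}
Is the set $\{\lambda : H^i(\lambda) \neq 0\}$ $p$-automatic for every $G$ and every $i$?
\end{question}

Our method does not answer it. Proposition \ref{prop:socle} detects the socle of the lowest cohomology module, but the socle of a later one can be hidden by higher extensions with the earlier ones. Testing against projective $G_1$-modules would detect it, but then the one-dimensionality in \eqref{eq:deg0}, on which all our bounds rest, is lost.

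A second problem is to make the automaton practical. For $\SL_3$ and for the incidence correspondence, the vanishing criteria take the same short form for all $p$. Our bound on the number of states shows no such uniformity.

\begin{question}
For fixed $G$, how does the number of states of the smallest automaton computing $\lo(\lambda)$ grow with $p$?
\end{question}

\end{document}
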